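# Gabrielov's Theorem of the Complement over Non-Archimedean Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a complete non-archimedean field of characteristic zero, and let $\mathcal F$ be a family of restricted power series over $K$ that is closed under differentiation. We prove that the expansion of $K$ by $\mathcal F$ is model complete relative to the valued field $K$. No closure under Weierstrass division is assumed and no auxiliary functions are added. We axiomatize the theory of this expansion and apply the result to $p$-adic fields and Laurent series fields. Over $\mathbb Q_p$ we obtain definable Skolem functions, and we show that the extra functions used in earlier model completeness theorems are in general not definable.

**Contents.** 1. Introduction · 2. Preliminaries · 3. The Taylor morphism · 4. Lifting the residue field · 5. Model completeness · 6. Consequences

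## 1. Introduction

A structure is *model complete* if all its definable sets are existentially definable. In geometric terms, the complement of a projection is again a projection. Gabrielov [Ga] proved that the real field is model complete when expanded by any family of restricted analytic functions that is closed under differentiation. Thus, to describe a set built from such functions, one needs only the functions and their derivatives. Wilkie [Wi] had proved this for restricted Pfaffian functions.

Over non-archimedean fields, the known theorems rest on Weierstrass division. Denef and van den Dries [DD] treated the family of all restricted power series over $\mathbb Z_p$. Cluckers and Lipshitz [CL1, CL2] treated Weierstrass systems, and full Tate algebras over other fields. For smaller families one has to define the coefficients of Weierstrass polynomials from their roots. Over algebraically closed fields this is possible, and there the analogue of Gabrielov's theorem is due to Lipshitz and Robinson [LR].

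Over $\mathbb Q_p$ the roots lie in finite extensions. Macintyre, for the exponential function, and Mariaule [M1], in general, therefore obtained model completeness only after adding *decomposition functions*, which describe the given functions on these extensions. Mariaule remarks in [M1, §2] that he knows of no general setting for theorems of this kind. In [M2, §1] he records that it is unknown whether the additional functions can be omitted, even for the exponential.

In this paper we prove the analogue of Gabrielov's theorem over every complete field of characteristic zero. Write $O$ for the valuation ring of $K$, and $K_{\mathcal F}$ for the valued field $K$ expanded by $\mathcal F$ (see 2.1).

**Theorem.** *Let $K$ be a complete, non-trivially valued, non-archimedean field of characteristic zero. Let $\mathcal F$ be a family of restricted power series over $K$ that is closed under differentiation. Then every subset of $O^m$ definable without parameters in $K_{\mathcal F}$ has the form*
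$$\{x\in O^m \mid \exists z\in O^n:\ (g_1(x,z),\dots,g_l(x,z))\in D\},$$
*where the $g_i$ are polynomials in the variables and the members of $\mathcal F$, and $D\subseteq K^l$ is definable without parameters in the valued field $K$ with one element $\pi$, $0<|\pi|<1$, named.*

Nothing is assumed about the residue field or the value group. Parameters can be included in $\mathcal F$ as constants. We also show the following.

- (a) The theory of $K_{\mathcal F}$ is axiomatized by the theory of the valued field, its own universal consequences, and Newton's lemma. See 5.6.
- (b) If $K$ is model complete as a valued field, then $K_{\mathcal F}$ is model complete. This covers all finite extensions of $\mathbb Q_p$, as well as $\mathbb C((t))$ and $\mathbb R((t))$. See 6.1.
- (c) The decomposition functions can be omitted from Mariaule's model completeness theorem, for every $\mathcal F$. See 6.2.
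- (d) For $K=\mathbb Q_p$ there are definable Skolem functions, and definable functions are piecewise implicitly defined. For finite $\mathcal F$, decidability reduces to existential sentences. See 6.3 and 6.4.
- (e) The decomposition functions are in general not definable, so the earlier theorems concern strictly larger structures. See 6.5.

Our main tool is a bound on chains of differential prime ideals in Tate algebras, applied to kernels of Taylor morphisms. It shows that certain approximate solutions are exact, and it lets us lift residue fields compatibly with $\mathcal F$. An embedding of valued fields then respects $\mathcal F$ up to infinitesimals, and Newton's lemma removes the error.

Several ideas are adapted from the real case. Nonsingular zeros and valuation inequalities are central in [Wi]. Residue fields of o-minimal structures are lifted in [DL], and those of restricted exponential fields in [BG]. The space of differentials in 4.3 is modelled on the one used by Kirby [Ki] for exponential fields.

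## 2. Preliminaries

Throughout, $K$ is as in the Theorem, and we fix $\pi\in K$ with $0<|\pi|<1$. For $K=\mathbb Q_p$ we take $\pi=p$. All fields contain $\pi$. The valuation of a field $M$ is written multiplicatively, its valuation ring is $O_M$, and $|x|=\max_i|x_i|$ for tuples. We abbreviate "existentially closed" to e.c.

**2.1. The structure $K_{\mathcal F}$.** A *restricted power series* is an element of a Tate algebra $K\langle X_1,\dots,X_n\rangle$, $n\ge0$. We write $\|\cdot\|$ for the Gauss norm. Let $A_n$ be the $\mathbb Q[\pi]$-subalgebra generated by the variables and all $f(X_{i_1},\dots,X_{i_r})$ with $f\in\mathcal F$, and let $A=\bigcup_n A_n$. We say that $\mathcal F$ is *closed under differentiation* if the partial derivatives of its members lie in $A$, and we assume this from now on. Then $A$ is closed under partial derivatives and under substitution of variables for variables.

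Choose $e_f\in\mathbb N$ with $\|\pi^{e_f}f\|\le1$. Let $A^\circ$ be the ring generated by $\pi$, the variables and the $\pi^{e_f}f(X_{i_1},\dots,X_{i_r})$. Every element of $A$ can be multiplied into $A^\circ$ by a positive integer and a power of $\pi$.

The language $\mathcal L_v$ consists of the ring operations, the relation $|x|\le|y|$ and the constant $\pi$. The language $\mathcal L_{\mathcal F}$ has in addition a symbol for each $f\in\mathcal F$. In $K_{\mathcal F}$ this symbol denotes $f$ on the unit polydisc and $0$ elsewhere. Finally, $\mathcal L$ is $\mathcal L_{\mathcal F}$ together with a relation symbol for each $\mathcal L_v$-formula.

**2.2. The theory $T$.** Let $h(X,Z)\in(A^\circ)^n$, where $Z$ has length $n$, and let $J=\det(\partial h/\partial Z)$. *Newton's lemma* says:

> If $a,z$ are tuples from $O$ and $|h(a,z)|<|J(a,z)|^2$, then there is $z'\in O^n$ with $h(a,z')=0$ and $|z'-z|<|J(a,z)|$.

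This holds in $K$. Moreover $z'$ is unique, $|z'-z|\le|h(a,z)|/|J(a,z)|$, and $|J(a,z')|=|J(a,z)|$. These three supplements are universal statements. Let $T$ be the $\mathcal L$-theory consisting of

- (T1) the $\mathcal L_v$-theory of $K$, with the definitions of the new relation symbols;
- (T2) the universal $\mathcal L$-sentences true in $K_{\mathcal F}$;
- (T3) Newton's lemma for all $h$ as above.

By a *model* we mean a model of $T$. A subfield $M$ of a model is *Newton closed* if it contains $z'$ whenever it contains $a$ and $z$. A subfield is a submodel exactly when it is $\mathcal L_v$-elementary, closed under $\mathcal F$, and Newton closed.

A *condition* is a formula $\psi(g_1(X,Z),\dots,g_l(X,Z))$, where $\psi$ is an $\mathcal L_v$-formula and $g_i\in A$. Unnest terms, and write each element outside $O$ as the inverse of an element of $O$. This shows that, for tuples from $O$, every existential $\mathcal L$-formula is equivalent to $\exists Z\in O^n$ followed by a condition. It also shows that a submodel $M$ is e.c. in $N$ if and only if every condition with parameters in $O_M$ that has a solution in $O_N^n$ has one in $O_M^n$.

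An *analytic model* is an elementary extension of $K$ in the language with all restricted power series. By (T2) and compactness, every model is a submodel of an analytic model. In an analytic model, evaluation at a point of $O^n$ is a $K$-algebra homomorphism on all of $K\langle X\rangle$.

**2.3. Coarsenings and rank.** A *coarsening* of $M$ is a valuation $w$ whose ring contains $O_M[1/\pi]$. We write $\mathfrak m_w$ for its maximal ideal, $wM$ for its value group and $\bar M$ for its residue field. The field $\bar M$ has characteristic zero and is valued by $\bar O_M=O_M/\mathfrak m_w$. The finest coarsening, with ring $O_M[1/\pi]$, is denoted by $w_0$. Coarsenings extend to coarsenings of larger valued fields.

For $0<|y|\le|\pi|$, we write $x\ll y$ if $|x|\le|y|^r$ for all $r\in\mathbb N$. These $x$ form the maximal ideal of the coarsening with ring $O_M[1/y]$. The *rank* of $M$ is the number of its non-trivial coarsenings. It is at least $r$ if and only if $M$ has nonzero elements $x_r\ll\dots\ll x_1\ll\pi$.

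**2.4. Taylor's formula and residue fields.** For $g\in A_n$, choose $e$ with $\|g\|\le|\pi|^{-e}$. By (T2), in every model we have
$$\Big|\,g(c')-\sum_{|\alpha|<r}\frac{\partial^\alpha g(c)}{\alpha!}(c'-c)^\alpha\Big|\le|\pi|^{-e}\,|c'-c|^r\qquad(c,c'\in O^n,\ r\ge0).\tag{2.1}$$
Hence, for any coarsening $w$ of a model $N$, the rule $g(\bar c)=\overline{g(c)}$ is well defined and makes $\bar N$ an $\mathcal L_{\mathcal F}$-structure.

Newton's lemma, applied after rescaling into $A^\circ$, gives the following.

> (H) Let $h\in A^\rho$ and let $J$ be its Jacobian determinant with respect to $\rho$ of the variables. Suppose that $c\in O_N^n$, $h(\bar c)=0$ and $J(\bar c)\ne0$. Then $h$ has exactly one zero that is congruent to $c$ modulo $\mathfrak m_w$ and differs from $c$ only in these $\rho$ coordinates. It lies in every Newton closed subfield containing $c$.

**2.5. Facts.** We use three standard results.

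1. *Ax–Kochen–Ershov.* Let $E\subseteq N$ be valued fields. Let $w$ be a coarsening of $N$ that is henselian on both fields, with non-trivial divisible value groups. If $\bar E\preceq\bar N$ in $\mathcal L_v$, then $E\preceq N$ in $\mathcal L_v$. This is the Ax–Kochen–Ershov theorem in residue characteristic zero, with the predicate $\bar O$ as extra structure on the residue field; see [Pa], [D2].
2. *Relative quantifier elimination* [Ba], [Fl]. For each $\mathcal L_v$-formula $\psi(y)$ there are finitely many $P_i\in\mathbb Z[\pi][y]$ and an integer $\nu\ge1$ with the following property. In a henselian field of characteristic zero, $\psi(y)\leftrightarrow\psi(y')$ holds whenever, for each $i$, either $P_i(y')=P_i(y)$ or $|P_i(y')-P_i(y)|<|\nu P_i(y)|$.
3. *Tate algebras.* The ring $B=K\langle Y_1,\dots,Y_n\rangle$ is Noetherian and regular, and $\operatorname{ht}P+\dim B/P=n$ for every prime $P$ [BGR]. The height of $P$ equals the rank modulo $P$ of the gradients of the elements of $P$. This is the Jacobian criterion in characteristic zero [Mat, Theorems 30.4 and 30.8].

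**2.6. Lemma.** *Let $N$ be a model of the $\mathcal L_v$-theory of $K$, and let $w$ be a coarsening of $N$.*

1. *The group $wN$ is divisible.*
2. *If $E$ is a relatively algebraically closed subfield of $N$ and $\bar E=\bar N$, then $E\preceq N$ in $\mathcal L_v$.*
3. *If $M\preceq N$ in $\mathcal L_v$, then $\bar M\preceq\bar N$ in $\mathcal L_v$.*

*Proof.* (1) For each $e\ge1$, the following holds in $K$, with $y$ a power of $\pi$, and so it holds in $N$:
$$\forall x\ne0\ \exists y:\ |\pi|^e\le|x/y^e|\le1.\tag{2.2}$$
This gives $w(x)=e\,w(y)$.

(2) First we check (2.2) in $E$. Given $x\in E^\times$, take $y\in N$ as in (2.2), and take $u\in E$ with the same residue as $x/y^e$. By Hensel's lemma, $x/u$ is an $e$-th power in $N$, hence in $E$. Since $|u|=|x/y^e|$, this proves (2.2) in $E$.

Now pass to an $\aleph_1$-saturated elementary extension $(N^*,E^*,w^*)$ of $(N,E,w)$. The fields $E^*$ and $N^*$ are henselian. They have the same residue field for $w^*$, hence also for $w_0$. Their $w_0$-value groups are non-trivial by saturation and divisible by (2.2). By 2.5(1) we get $E^*\preceq N^*$, and so $E\preceq N$.

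(3) Take a maximal subfield $k$ of the valuation ring of $w$ on $M$, containing $\pi$. Extend it to a maximal subfield $k'$ of the valuation ring of $w$ on $N$. By Hensel's lemma these map onto $\bar M$ and $\bar N$, and they are relatively algebraically closed in $M$ and $N$. By (2), $k\preceq M\preceq N$ and $k'\preceq N$. Hence $k\preceq k'$. ∎

**2.7. Implicit closure.** Let $N$ be a model and $S\subseteq O_N$. A *nonsingular zero over $S$* is a tuple $z\in O_N^n$ such that $h(s,z)=0$ and $\det(\partial h/\partial Z)(s,z)\ne0$, for some $h\in A^n$ and some tuple $s$ from $S$. Let $\operatorname{cl}(S)$ be the set of quotients of coordinates of such zeros. For a subfield $k$ we write $\operatorname{cl}(k,c)=\operatorname{cl}(O_k\cup\{c_1,\dots,c_n\})$.

Systems can be stacked, and the resulting Jacobian is block triangular. So finitely many coordinates always occur in a single nonsingular zero, and a nonsingular zero over such coordinates extends to one over $S$. Apply this to the equations
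$$Z-X_1,\quad Z-X_1\pm X_2,\quad Z-X_1X_2,\quad X_2Z-X_1,\quad Z-\pi,\quad Z-\pi^{e_f}f(X),$$
and to minimal polynomials with denominators cleared. We find that $\operatorname{cl}(S)$ is a subfield containing $S$, and that its valuation ring is the set of these coordinates. It is closed under $\mathcal F$, Newton closed, and relatively algebraically closed in $N$. By 2.6(2), it is a submodel as soon as it has the same residue field as $N$ for some coarsening.

## 3. The Taylor morphism

In this section we bound chains of differential primes. We deduce two statements saying that a sufficiently small value of a function is zero.

**3.1. Tangential derivations.** Divide the variables $Y$ into $m$ *parameters*, $\rho$ *bound* variables and $d$ *free* variables. Let $h\in K\langle Y\rangle^\rho$, and let $J\neq0$ be its Jacobian determinant with respect to the bound variables. (If $\rho=0$, then $J=1$.) Put $R=K\langle Y\rangle[1/J]$.

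For each free variable $Y_j$ there is a unique $R$-linear combination $\delta_j$ of the partial derivatives that sends $Y_j$ to $1$ and annihilates $h$, the parameters and the other free variables. The $\delta_j$ commute, since each commutator is such a combination and annihilates $h$ and all variables that are not bound. By Cramer's rule, $\pm J\delta_jg$ is the Jacobian determinant of $(h,g)$ with respect to the bound variables and $Y_j$. In particular, if $h$ and $g$ are from $A$, then $J\delta_jg\in A$.

An ideal of $R$ is *differential* if it is stable under all $\delta_j$. For a prime $P$ of $R$, the Taylor morphism
$$R\longrightarrow (R/P)[[t_1,\dots,t_d]],\qquad u\longmapsto\sum_\alpha\frac{\delta^\alpha u+P}{\alpha!}\,\mathbf t^\alpha$$
is a ring homomorphism (see, for example, [LT, §3]). Its kernel
$$P^\Delta=\{u\in R\mid\delta^\alpha u\in P\text{ for all }\alpha\}$$
is therefore prime. It is the largest differential ideal contained in $P$.

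**3.2. Lemma.** *A chain of differential primes of $R$ containing $h$ has at most $m+1$ members.*

*Proof.* Let $Q$ be such a prime, and consider the gradients modulo $Q$ of the elements of $Q\cap K\langle Y\rangle$. Their rank is at least $\rho$, because $h\subseteq Q$ and $J\notin Q$. They annihilate the $d$ vectors $(\delta_jY_i)_i$, which are linearly independent modulo $Q$. So their rank is at most $m+\rho$. By 2.5(3), $\rho\le\operatorname{ht}Q\le m+\rho$. ∎

**3.3. Corollary.** *Assume $m=0$. Let $c$ be a tuple from the valuation ring of an analytic model, and let $w$ be a coarsening. Suppose that $h(c)=0$ and $J(c)\notin\mathfrak m_w$. If $u\in R$ satisfies $\delta^\alpha u(c)\in\mathfrak m_w$ for all $\alpha$, then $u(c)=0$.*

*Proof.* Let $P_0=\{v\in R\mid v(c)\in\mathfrak m_w\}$ and $P_1=\{v\in R\mid v(c)=0\}$. The primes $P_1^\Delta\subseteq P_0^\Delta$ contain $h$, so they are equal by 3.2. Hence $u\in P_0^\Delta\subseteq P_1$. ∎

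With parameters we obtain the following gap principle.

**3.4. Proposition.** *Write $Y=(X,Z)$, where $X$ is the tuple of parameters. Assume that $h\in A^\rho$, and let $G$ be a finite tuple from $A$ that generates a differential ideal of $R$. Let $M$ be a model, $a\in O_M^m$ and $\eta\in M^\times$. Then there is $\varepsilon\in M^\times$ such that, for all tuples $z$ from $O_M$,*
$$h(a,z)=0,\quad|J(a,z)|\ge|\eta|,\quad|G(a,z)|\le|\varepsilon|\quad\Longrightarrow\quad G(a,z)=0.$$

*Proof.* We may assume $|\eta|\le|\pi|$. Suppose there is no such $\varepsilon$. By compactness, some analytic model containing $M$ has tuples $z_0,\dots,z_m$ from its valuation ring with $h(a,z_j)=0$, $|J(a,z_j)|\ge|\eta|$ and
$$0\ne x_{m+1}\ll\dots\ll x_1\ll x_0:=\eta,$$
where $x_{j+1}$ is an entry of $G(a,z_j)$ of maximal absolute value.

Apply 3.1 to the system $h(X,Z_0),\dots,h(X,Z_m)$, which still has $m$ parameters. Its tangential derivations are those of the separate blocks. So each $G(X,Z_j)$ generates a differential ideal of the corresponding ring $R'$. For $0\le i\le m+1$, put
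$$P_i=\{u\in R'\mid u(a,z_0,\dots,z_m)\ll x_i\}.$$
These are primes, because each $J(a,z_j)$ is a unit in $O[1/x_i]$. They decrease with $i$ and contain the system.

For $i\le m$, the tuple $G(X,Z_i)$ lies in $P_i$, hence in $P_i^\Delta$, but it does not lie in $P_{i+1}$. Thus $P_0^\Delta\supsetneq\dots\supsetneq P_{m+1}^\Delta$, which contradicts 3.2. ∎

## 4. Lifting the residue field

In 4.1–4.5 we fix a model $N$ and a coarsening $w$, and write $\bar O=\bar O_N$. A *lift* is an $\mathcal L_{\mathcal F}$-embedding $\sigma:\bar N\to N$ such that $\overline{\sigma(x)}=x$ for all $x$. We construct lifts that respect a given submodel.

**4.1. Tangent spaces.** For $\bar c\in\bar O^n$, let $I(\bar c)=\{g\in A_n\mid g(\bar c)=0\}$. Let $V(\bar c)\subseteq\bar N^n$ be the common kernel of the gradients at $\bar c$ of the elements of $I(\bar c)$. Write $\xi_1,\dots,\xi_n$ for the coordinate functions on $V(\bar c)$. A tuple $c\in O_N^n$ with residue $\bar c$ is a *faithful representative* of $\bar c$ if all elements of $I(\bar c)$ vanish at $c$.

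**4.2. Lemma.** *Let $U\subseteq\{1,\dots,n\}$ be such that $(\xi_j)_{j\in U}$ is a basis of the dual of $V(\bar c)$.*

1. *Any representatives $c_j$ of the $\bar c_j$, $j\in U$, extend uniquely to a faithful representative $c$. If $M$ is a submodel, $\bar c\in\bar M^n$ and $c_j\in M$ for $j\in U$, then $c\in M^n$.*
2. *If $U_0\subseteq U$ and $\xi_l$ lies in the span of $(\xi_j)_{j\in U_0}$, then $c_l$ depends only on $(c_j)_{j\in U_0}$.*

*Proof.* Choose a tuple $h$ from $I(\bar c)$ whose gradients form a basis of the span of all the gradients. Apply 3.1 with no parameters and with free variables $X_j$, $j\in U$. By the choice of $U$ we have $J(\bar c)\ne0$. The vectors $(\delta_jX_i(\bar c))_i$ form the basis of $V(\bar c)$ dual to $(\xi_j)_{j\in U}$. Hence the ideal $I'=I(\bar c)[1/J]$ of $A_n[1/J]$, which consists of the elements vanishing at $\bar c$, is stable under the $\delta_j$.

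(1) By (H) there is a unique representative $c$ with the prescribed coordinates and $h(c)=0$, and it lies in $M^n$ under the stated assumptions. For $g\in I(\bar c)$, all $\delta^\alpha g(c)$ lie in $\mathfrak m_w$. So $g(c)=0$ by 3.3.

(2) Let $c,c'$ be faithful representatives that agree on $U_0$. Then $(c,c')$ is a zero of the system
$$h(X),\qquad h(X'),\qquad X'_j-X_j\quad(j\in U_0).$$
Take as free variables the $X_j$ with $j\in U$ and the $X'_j$ with $j\in U\setminus U_0$. The Jacobian determinant is then $\pm J(X)J(X')$. The tangential derivations are $\delta_j$ and $\delta'_j$ for $j\in U\setminus U_0$, and $\delta_j+\delta'_j$ for $j\in U_0$.

We claim that every iterated derivative of $u=X_l-X'_l$ has residue $0$ at $(c,c')$. By assumption, $\delta_jX_l\in I'$ for $j\in U\setminus U_0$. This proves the claim for derivatives involving some $\delta_j$ or $\delta_j'$ with $j\notin U_0$. The other derivatives have the form $v(X)-v(X')$ with $v\in A_n[1/J]$, and for these the claim holds because $c$ and $c'$ have the same residue. By 3.3, $c_l=c'_l$. ∎

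**4.3. Differentials.** We read finite sets $S\subseteq\bar O$ as tuples. If $S\subseteq S'$, then $V(S')$ projects into $V(S)$. Let $\Omega$ be the direct limit of the duals of the $V(S)$. For $x\in\bar O$, let $dx\in\Omega$ be the image of the coordinate function $\xi_x$. The $dx$ span $\Omega$. Fix $B\subseteq\bar O$ such that $(d\beta)_{\beta\in B}$ is a basis.

**4.4. Theorem.** *Choose a representative $\sigma(\beta)\in O_N$ of each $\beta\in B$.*

1. *This choice extends to a unique lift $\sigma$.*
2. *If $B_0\subseteq B$ and $dx$ lies in the span of $(d\beta)_{\beta\in B_0}$, then $\sigma(x)$ depends only on $\sigma|_{B_0}$.*
3. *Let $M$ be a submodel such that $\bar M$ is e.c. in $\bar N$ in $\mathcal L_{\mathcal F}$. Suppose that the $d\beta$ with $\beta\in B\cap\bar M$ span all $dx$ with $x\in\bar O_M$, and that $\sigma(B\cap\bar M)\subseteq M$. Then $\sigma(\bar M)\subseteq M$.*

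*Proof.* Let $S\subseteq\bar O$ be finite. The $\xi_\beta$ with $\beta\in S\cap B$ are linearly independent on $V(S)$, because their images in $\Omega$ are. By 4.2(1), $S$ has a faithful representative that agrees with $\sigma$ on $S\cap B$. Call such a representative *normalized*.

Say that $S$ *determines* $x\in S$ if, on $V(S)$, the function $\xi_x$ lies in the span of the $\xi_\beta$ with $\beta\in S\cap B$. Every $x$ is determined by some $S$, and then by all larger finite sets. By 4.2(2), all normalized representatives of such an $S$ have the same entry at $x$. Since normalized representatives restrict to normalized representatives, this entry does not depend on $S$. We call it $\sigma(x)$. Assertion (2) follows from 4.2(2).

Every finite set lies in a finite set that determines all its elements. So $\sigma$ gives a faithful representative of each finite set. Hence $\sigma:\bar O\to O_N$ is a ring homomorphism that fixes $\pi$ and commutes with each $\pi^{e_f}f$. Its extension to the fraction field is a lift. Conversely, any lift with the given values on $B$ yields normalized representatives, so it equals $\sigma$. This proves (1).

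For (3), let $x\in\bar O_M$. There are a finite set $S$, containing $x$ and some $\beta_1,\dots,\beta_r\in B\cap\bar M$, and $g_1,\dots,g_s\in I(S)$, such that
$$e_x=\sum_i\lambda_ie_{\beta_i}+\sum_j\mu_j\nabla g_j(S)\qquad(\lambda_i,\mu_j\in\bar N).$$
Here the $e_y$ are the standard basis vectors. The existence of the other entries of $S$, and of the $\lambda_i,\mu_j$, satisfying this equation and $g_j(S)=0$, is an existential statement about $x,\beta_1,\dots,\beta_r$. So it holds in $\bar M$. After identifying variables at which entries coincide, we obtain a finite subset of $\bar O_M$ that determines $x$. By 4.2(1) it has a normalized representative in $M$. Thus $\sigma(x)\in M$. ∎

**4.5. Corollary.** *The image of a lift is a submodel of $N$. In particular $\bar N$ is a model. If $M$ is a submodel of $N$, then $\bar M$ is a submodel of $\bar N$. If moreover $\bar M$ is e.c. in $\bar N$, then there is a lift $\sigma$ with $\sigma(\bar M)\subseteq M$.*

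*Proof.* Let $k=\sigma(\bar N)$. It is closed under $\mathcal F$. It is relatively algebraically closed, because $w$ is trivial on algebraic extensions of $k$. So $k$ is $\mathcal L_v$-elementary by 2.6(2). If $z'$ is the zero given by Newton's lemma for data from $k$, then $\sigma(\bar z')$ is a zero congruent to $z'$. By uniqueness it equals $z'$. Thus $k$ is a submodel.

Applied to $M$, this shows that $\bar M$ is a model, and it is a submodel of $\bar N$ by 2.6(3). For the last assertion, choose $B$ by extending a maximal independent family of differentials of elements of $\bar O_M$, and use 4.4(3). ∎

These results also apply to the family of all restricted power series. So an analytic model has a lift for $w_0$ that commutes with all of them. We call it an *analytic lift*.

**4.6. Lemma.** *Let $N$ be a model and $c\in O_N^n$.*

1. *If $N$ is analytic and $k$ is the image of an analytic lift, then $\operatorname{cl}(k,c)$ has rank at most $n$. Hence $\operatorname{cl}(c)$ has rank at most $n$ in every model.*
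2. *Let $k$ be a submodel that is e.c. in $N$. Suppose that $\operatorname{cl}(k,c)$ contains nonzero elements $x_r\ll\dots\ll x_1$, and that $|x_1|<|y|$ for all $y\in k^\times$. Then $r\le n$.*

*Proof.* (1) Suppose that $0\ne x_r\ll\dots\ll x_1\ll x_0:=\pi$ in $\operatorname{cl}(k,c)$. Then $x_1,\dots,x_r$ are coordinates of a nonsingular zero $z\in O_N^l$ of a system $h(s,c,Z)$, with $s$ a tuple from $O_k$. Enlarge $s$ so that it includes the lifts of the residues of $c$ and $z$. In $K\langle S,X,Z\rangle$, put
$$P_i=\{u\mid u(s,c,z)\ll x_i\}\quad(0\le i<r),\qquad P_r=\{u\mid u(s,c,z)=0\}.$$
These primes satisfy $P_0\supsetneq\dots\supsetneq P_r$.

Let $Q\subseteq K\langle S\rangle$ be the ideal of series vanishing at $s$. Since the lift is analytic, $u(s)\ll\pi$ implies $u\in Q$. So $P_0$ is the preimage of $Q$ under a surjection onto $K\langle S\rangle$, which substitutes variables from $S$ for $X$ and $Z$. By 2.5(3), $\operatorname{ht}P_0=\operatorname{ht}Q+n+l$. On the other hand, $P_r$ contains $Q$ and $h$, so the Jacobian criterion gives $\operatorname{ht}P_r\ge\operatorname{ht}Q+l$. Hence $r\le n$.

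(2) The $x_i$ are coordinates of a nonsingular zero of a system $h(s,c,Z)$ with $s\in O_k^m$. Let $\varepsilon\in k^\times$ and $e\in\mathbb N$. Since $k$ is e.c. in $N$, it contains a tuple $c'$ and a nonsingular zero of $h(s,c',Z)$ whose corresponding coordinates satisfy
$$0<|x'_1|<|\varepsilon|,\qquad 0<|x'_{i+1}|\le|x'_i|^e.$$
Repeat this $m+1$ times. Start with $\varepsilon=\pi^e$, and at each later step let $\varepsilon$ be the $e$-th power of the last $x_r'$. By compactness, an elementary extension of $k$ has $n$-tuples $c^0,\dots,c^m$ such that $\operatorname{cl}(s,c^0,\dots,c^m)$ has rank at least $(m+1)r$. By (1), $(m+1)r\le m+(m+1)n$. So $r\le n$. ∎

## 5. Model completeness

We first treat models of finite rank, by induction on the rank. We then reduce the general case to this one.

**5.1. Definition.** Let $M\subseteq N$ be models. An *approximate embedding* of $N$ over $M$ is an $\mathcal L_v$-elementary map $\iota:N\to M^*$, where $M^*$ is an $\mathcal L$-elementary extension of $M$, such that $\iota$ is the identity on $M$ and
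$$g(\iota c)\equiv\iota(g(c))\pmod{\mathfrak n}\qquad(g\in A_n,\ c\in O_N^n).$$
Here
$$\mathfrak n=\{y\in M^*\mid |y|<|\iota x|\text{ for all }x\in N^\times\}.$$
This is the maximal ideal of a coarsening of $M^*$ that is trivial on $\iota(N)$.

**5.2. Lemma.** *Suppose that $N$ has an approximate embedding over $M$.*

1. *If for each $x\in N^\times$ there is $\eta\in M^\times$ with $|\eta|\le|x|$, then $M$ is e.c. in $N$.*
2. *Suppose that $t\in N^\times$ and $|t|<|y|$ for all $y\in M^\times$. Then every condition over $M$ with a solution in the valuation ring of $\operatorname{cl}(M,t)$ has one in $O_M$.*

*Proof.* Consider a condition $\psi(g_1(a,Z),\dots,g_l(a,Z))$, with $a\in O_M^m$ and a solution $b\in O_N^n$. Let the $P_i$ be as in 2.5(2). Let $\Sigma$ be the finite set of those $P_i(g_1,\dots,g_l)\in A$ that vanish at $(a,b)$. It suffices to find $z\in O_{M^*}^n$ such that
$$z\equiv\iota b\pmod{\mathfrak n}\qquad\text{and}\qquad g(a,z)=0\ \text{ for all }g\in\Sigma.\tag{5.1}$$
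Indeed, then $g(a,z)\equiv\iota(g(a,b))$ modulo $\mathfrak n$ for all $g\in A$. Since $\iota$ is $\mathcal L_v$-elementary, 2.5(2) shows that $z$ solves the condition in $M^*$. So there is a solution in $M$.

(1) Let $I\subseteq A_{m+n}$ be the ideal of elements vanishing at $(a,b)$. Choose $\rho$ maximal such that some $h\in I^\rho$ has a Jacobian determinant $J$, with respect to $\rho$ of the variables $Z$, that is nonzero at $(a,b)$. Apply 3.1 with parameters $X$. By maximality of $\rho$, we have $J\delta_jg\in I$ for all $g\in I$. So $IR$ is a differential ideal. As $R$ is Noetherian, $IR$ is generated by a finite tuple $G$ from $I$, and we may assume that $G$ includes $\Sigma$.

Take $\eta\in M^\times$ with $|\eta|\le|J(a,b)|$, and take $\varepsilon\in M^\times$ as in 3.4. The implication in 3.4 is first order, so it also holds in $M^*$. By (H) in $M^*$, there is $z\equiv\iota b$ modulo $\mathfrak n$ with $h(a,z)=0$. Then $|J(a,z)|\ge|\eta|$, and the entries of $G(a,z)$ lie in $\mathfrak n$. Hence $G(a,z)=0$, which gives (5.1).

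(2) After enlarging $a$ and $b$, we may assume that $b$ is a nonsingular zero of a system $h(a,t,Z)$. By (H) in $M^*$, there is a nonsingular zero $z\equiv\iota b$ of $h(a,\iota t,Z)$. For $g\in\Sigma$, the element $g(a,z)$ lies in $\operatorname{cl}(M,\iota t)$, computed in $M^*$. It also lies in $\mathfrak n$, so $g(a,z)\ll\iota t$. Now 4.6(2), applied to $M\preceq M^*$ with $n=1$, forces $g(a,z)=0$. ∎

**5.3. Lemma.** *Let $M\subseteq N$ be models. Then $N$ has an approximate embedding over $M$ in each of the following cases.*

1. *$N$ has rank $0$.*
2. *$w$ is a coarsening of $N$ with archimedean value group, $\sigma$ is a lift, and $M=\sigma(\bar N)$.*
3. *$w$ and $\sigma$ are as in* (2)*, except that now $w$ is non-trivial on $M$, $\sigma(\bar M)\subseteq M$, and $\bar M$ is e.c. in $\bar N$.*

*Proof.* (1) Let $\iota$ be any $\mathcal L_v$-elementary map over $M$ into a sufficiently saturated $M^*$. For $g\in A$ and $e\in\mathbb N$, some Taylor polynomial of $g$ at $0$ differs from $g$ by at most $|\pi|^e$ on $O^n$. This holds in all models by (T2). The coefficients $\partial^\alpha g(0)/\alpha!$ lie in $M$, so $|g(\iota c)-\iota(g(c))|\le|\pi|^e$ for all $e$. Since $N$ has rank $0$, this difference lies in $\mathfrak n$.

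For (2) and (3), put $k_N=\sigma(\bar N)$. It suffices to find an $\mathcal L_v$-elementary map $\iota:N\to M^*$ over $M$ whose restriction to $k_N$ is an $\mathcal L_{\mathcal F}$-embedding. To see this, let $c\in O_N^n$ and $c_0=\sigma(\bar c)$. Then $\iota$ maps the Taylor polynomials of $g$ at $c_0$ to those at $\iota c_0$. By (2.1),
$$|g(\iota c)-\iota(g(c))|\le|\pi|^{-e}\,|\iota(c-c_0)|^r\qquad\text{for all }r.$$
The entries of $c-c_0$ lie in $\mathfrak m_w$ and $wN$ is archimedean. So the difference on the left lies in $\mathfrak n$.

In case (2), any $\mathcal L_v$-elementary map over $M$ will do.

In case (3), put $k_M=\sigma(\bar M)$. Let $(M^*,k^*,w^*)$ be an $|N|^+$-saturated elementary extension of $(M,k_M,w)$. As $k_M$ is e.c. in $k_N$, there is an $\mathcal L$-embedding $j:k_N\to k^*$ over $k_M$.

Let $y_1,\dots,y_s\in k_N$ be linearly independent over $k_M$, and let $x_1,\dots,x_s\in M$ satisfy $\min_iw(x_i)=0$. The elements $\sum x_iy_i$ and $\sum x_i\,j(y_i)$ have the same residues as $y=\sum\sigma(\bar x_i)y_i$ and $j(y)$, respectively, and $y\ne0$. It follows that $j$ and the identity of $M$ combine to an embedding $Mk_N\to M^*$. This embedding carries $w$ to $w^*$ and induces $j$ on residue fields. Also $w(Mk_N)=wM$.

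Extend the embedding to the henselization $E\subseteq N$ of $(Mk_N,w)$. The extension still induces $j$ on residue fields. It is therefore an $\mathcal L_v$-embedding, since $O$ is the preimage of $\bar O$. The group $wE=wM$ is non-trivial, and it is divisible by 2.6(1). By 2.5(1), both $E\subseteq N$ and $E\to M^*$ are $\mathcal L_v$-elementary. By saturation, $E\to M^*$ extends to the required map $\iota$. ∎

**5.4. Proposition.** *If $M\subseteq N$ are models and $N$ has finite rank, then $M$ is e.c. in $N$.*

*Proof.* We use induction on the rank of $N$. In rank $0$, apply 5.3(1) and 5.2(1), taking for $\eta$ a power of $\pi$.

In positive rank, let $w$ be the coarsest non-trivial coarsening of $N$. Then $wN$ is archimedean and $\bar N$ has smaller rank. By 4.5 and induction, $\bar M$ is e.c. in $\bar N$, and there is a lift $\sigma$ with $\sigma(\bar M)\subseteq M$.

*Case 1: $w$ is non-trivial on $M$.* Then $wM$ is cofinal in $wN$, and we apply 5.3(3) and 5.2(1).

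*Case 2: $w$ is trivial on $M$.* Then $M=\sigma(\bar M)$, so $M$ is e.c. in $k=\sigma(\bar N)$. Choose a nonzero $t\in\mathfrak m_w$, and let $N_1=\operatorname{cl}(k,t)$. This is a submodel by 2.7. By 5.3(2) and 5.2(2), $k$ is e.c. in $N_1$. By Case 1, $N_1$ is e.c. in $N$. Hence $M$ is e.c. in $N$. ∎

We can now extend the valuation inequality 4.6(1) to lifts that respect only $\mathcal F$.

**5.5. Proposition.** *Let $N$ be an analytic model, and let $k$ be the image of any lift $\sigma$ for $w_0$. For $c\in O_N^n$, the rank of $\operatorname{cl}(k,c)$ is at most $n$.*

*Proof.* Suppose that $0\ne x_r\ll\dots\ll x_1\ll\pi$ in $\operatorname{cl}(s,c)$, where $s$ is a finite tuple from $O_k$. Let $B$ be as in 4.3. Choose a finite $B_0\subseteq B$ such that all $d\bar s_i$ lie in the span of $(d\beta)_{\beta\in B_0}$. Let $\tau$ be an analytic lift, and put
$$N'=\operatorname{cl}\big(\tau(\bar N),\,s,\,\sigma(B_0),\,c\big).$$
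This is a submodel by 2.7, and it has finite rank by 4.6(1).

Let $\sigma'$ be the lift that agrees with $\sigma$ on $B_0$ and with $\tau$ on $B\setminus B_0$. By 4.4(3), its image $k'$ lies in $N'$. By 4.4(2), $k'$ contains $s$. By 5.4, $k'$ is e.c. in $N'$. The $x_i$ lie in $\operatorname{cl}(k',c)$, computed in $N'$. Since $k'$ has rank $0$, we have $|x_1|<|y|$ for all nonzero $y\in k'$. Now 4.6(2) gives $r\le n$. ∎

**5.6. Theorem.** *The theory $T$ is model complete, and it axiomatizes the $\mathcal L$-theory of $K_{\mathcal F}$.*

*Proof.* Let $M\subseteq N$ be models. By Robinson's test, we have to show that $M$ is e.c. in $N$. We may enlarge $N$ and assume that it is analytic. The residue fields for $w_0$ are models of rank $0$, so $\bar M$ is e.c. in $\bar N$ by 5.4. By 4.5 there is a lift $\sigma$ with $\sigma(\bar M)\subseteq M$.

Consider a condition with parameters $a\in O_M^m$ and a solution $b\in O_N^n$. The field $N'=\operatorname{cl}(\sigma(\bar N),a,b)$ is a submodel, and it has finite rank by 5.5. The field $M'=M\cap N'$ is closed under $\mathcal F$ and Newton closed. It is relatively algebraically closed in $M$ and contains $\sigma(\bar M)$. So it is a submodel by 2.6(2). By 5.4, $M'$ is e.c. in $N'$. Hence the condition has a solution in $M'\subseteq M$.

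Thus $T$ is model complete. Every model embeds into an analytic model, and this embedding is now elementary. So every model is elementarily equivalent to $K_{\mathcal F}$. ∎

By the description of existential formulas in 2.2, this proves the Theorem of the introduction.

## 6. Consequences

**Summary.** We obtain model completeness in the original languages in 6.1 and 6.2. For $\mathbb Q_p$ we describe definable functions in 6.3 and treat decidability in 6.4. In 6.5 we show that decomposition functions need not be definable.

**6.1. Corollary.** *If the $\mathcal L_v$-theory of $K$ is model complete, then so is the $\mathcal L_{\mathcal F}$-theory of $K_{\mathcal F}$.*

*Proof.* Each new relation of $\mathcal L$, and its negation, is equivalent to an existential $\mathcal L_v$-formula. Apply 5.6. ∎

The hypothesis holds for finite extensions of $\mathbb Q_p$ by [PR, Theorem 5.1]. By the Ax–Kochen–Ershov theorem it also holds for $k((t))$, with $\pi=t$, whenever $k$ is a model complete field of characteristic zero.

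**6.2. Corollary.** *Let $\mathcal F$ be a family of restricted power series with coefficients in $\mathbb Z_p$ that is closed under differentiation. Then the ring $\mathbb Z_p$, expanded by $\mathcal F$, is model complete in the language of rings with symbols for $\mathcal F$.*

*Proof.* In $\mathbb Z_p$, we have $|x|\le|y|$ if and only if $\exists z\ (x=zy)$. We have $|x|>|y|$ if and only if $x\ne0$ and $\exists z\ (y=pzx)$. So an extension of models of this theory induces an $\mathcal L_{\mathcal F}$-extension of fraction fields. That extension is elementary by 6.1. ∎

For example, let $q=p$ for odd $p$ and $q=4$ for $p=2$, and put $E(x)=\exp(qx)$. Taking $\mathcal F=\{E\}$ gives the case left open in [M2, §1].

**6.3. Corollary.** *Let $K=\mathbb Q_p$.*

1. *The theory of $K_{\mathcal F}$ has definable Skolem functions.*
2. *Let $\varphi:\mathbb Z_p^m\to\mathbb Z_p$ be definable without parameters. Then there are finitely many square systems $h(X,Z)$ from $A$ such that, for each $a\in\mathbb Z_p^m$, the value $\varphi(a)$ is the first coordinate of a nonsingular zero of one of the $h(a,Z)$.*

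*Proof.* (1) Let $D$ be a definably closed subset of a model $N$. It is a subfield closed under $\mathcal F$. It is Newton closed, by the uniqueness in Newton's lemma. It is $\mathcal L_v$-elementary, because $p$-adically closed fields have definable Skolem functions [D1]. So $D\preceq N$ by 5.6. This is equivalent to (1).

(2) Relatively algebraically closed subfields of $p$-adically closed fields are elementary [PR, Theorems 3.4 and 5.1]. So for any tuple $a$ from the valuation ring of a model, $\operatorname{cl}(a)$ is a submodel. It is elementary by 5.6, and hence contains $\varphi(a)$. Now use compactness. ∎

**6.4. Corollary.** *Let $K=\mathbb Q_p$ and let $\mathcal F$ be finite. The theory of $K_{\mathcal F}$ is decidable if and only if its existential $\mathcal L_{\mathcal F}$-theory is decidable.*

*Proof.* The set (T1) is decidable and (T3) is recursively enumerable. Since $\mathbb Q_p$ is decidable and model complete, each universal $\mathcal L$-sentence can be converted effectively into an equivalent universal $\mathcal L_{\mathcal F}$-sentence. So if the existential theory is decidable, then $T$ is recursively enumerable. It is complete by 5.6, hence decidable. The converse is clear. ∎

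Finally, let $\lambda\notin\mathbb Q_p$ with $\lambda^2\in\mathbb Z_p$. The decomposition functions of $E$ for $\mathbb Q_p(\lambda)$ are the restricted series $C,S$ over $\mathbb Z_p$ given by $E(\lambda x)=C(x)+\lambda S(x)$. The next result is a $p$-adic counterpart of Bianconi's theorem on the restricted sine [Bi], and like that theorem it rests on [Ax].

**6.5. Proposition.** *The function $C$ is not definable in $(\mathbb Z_p,+,\cdot,E)$, even with parameters.*

*Proof.* Suppose it is. Apply 6.3(2) to the family consisting of $E$ and all constants. The nonsingular zeros of each system $h(x,Z)$ lie on countably many graphs of convergent power series on balls. On one of these graphs the first coordinate agrees with $C$ at infinitely many points, hence identically by Strassmann's theorem.

Expand at a point $x_0$ of that ball. We obtain $z_0=x_0+t$ and $z_1,\dots,z_n\in\mathbb Q_p[[t]]$ with $z_1=C(z_0)$, $h(z_0,\dots,z_n)=0$, and nonzero Jacobian determinant with respect to $z_1,\dots,z_n$. Put $y_i=E(z_i)$ and $L=\mathbb Q_p(z,y)$. Let $r$ be the dimension of the $\mathbb Q$-span of the $z_i$ modulo constants.

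In $\Omega_{L/\mathbb Q_p}$, consider the forms $\omega_i=dy_i/y_i-q\,dz_i$. If $\sum m_iz_i$ is constant, with $m_i\in\mathbb Z$, then $\prod y_i^{m_i}$ is constant, and so $\sum m_i\omega_i=0$. Hence the $\omega_i$ span a space of dimension at most $r$. Modulo this space, differentiating $h=0$ shows that $dz_0$ spans $\Omega_{L/\mathbb Q_p}$. Thus $\operatorname{trdeg}(L/\mathbb Q_p)\le r+1$.

Now work in $\mathbb Q_p(\lambda)((t))$. The element $\lambda z_0$ is not in the $\mathbb Q$-span of the $z_i$ modulo constants, since its derivative $\lambda$ does not lie in $\mathbb Q_p((t))$. Ax's theorem [Ax, Theorem 3] says that $s$ elements which are $\mathbb Q$-linearly independent modulo constants generate, together with their exponentials, an extension of the constants of transcendence degree at least $s+1$. So $L(\lambda,E(\lambda z_0))$ has transcendence degree at least $r+2$ over $\mathbb Q_p(\lambda)$. But $E(\lambda z_0)+E(\lambda z_0)^{-1}=2z_1$, so this field is algebraic over $L$. This is a contradiction. ∎
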